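\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbf M}
\newcommand{\ee}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\bi}{{\boldsymbol i}}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Pcal}{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Facets and confinement]{Facets and confinement for families of integer-valued gradient fields}
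\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a $\Z^m$-valued gradient field on $\Z^d$, $d\ge3$, whose weight has a strictly positive Fourier transform. We show, with no restriction on the temperature, that a step of the field costs a free energy proportional to its area and that the covariance operator is bounded on $\ell^2$. In particular, the surface tension of the solid-on-solid model has a cusp at zero tilt at all temperatures. By duality, three-dimensional lattice gauge theories with a central circle in the gauge group, such as $U(N)$ with the Wilson action, obey the area law at every coupling.
\end{abstract}

\maketitle

\noindent{\it Keywords and phrases.} Gradient field, step free energy, roughening, renormalisation, area law.

\section{Introduction}

In this paper we prove that a gradient field on $\Z^d$, $d\ge3$, ceases to be massless when it is restricted to integer values, however high the temperature. The estimates are uniform over a family of vector-valued fields. Apart from a moment bound, the family is defined by one condition: the weight of a gradient has a strictly positive Fourier transform. We show that the step free energy is positive (Theorem~\ref{T:step}) and that the susceptibility is finite (Theorem~\ref{T:var}).

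For comparison, the real-valued gradient Gaussian field with covariance $(\nabla^*A\nabla)^{-1}$ behaves quite differently. Its sum over a cube of side $L$ has variance of order $L^{d+2}$, and a unit step in the boundary values is smoothed out at a cost much smaller than $L^{d-1}$. Adams, Koteck\'y and M\"uller \cite{AKM13} constructed a finite range decomposition of this covariance for general elliptic $A$. It underlies renormalisation group proofs that small perturbations depending on the gradient leave the field massless \cite{ABKM19}. The height of a crystal surface, however, is discrete, and integrality is a periodic perturbation of the field itself. For $d=2$ it can be irrelevant at high temperature \cite{FS81}. For $d\ge3$ it is expected to be relevant at all temperatures, so that the crystal keeps its facet. In dual variables this is Polyakov's mechanism of confinement in three dimensions \cite{Pol77}.

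For the scalar Gaussian weight in $d=3$, which is dual to the $U(1)$ gauge theory with Villain action, positivity of the step free energy was proved by G\"opfert and Mack \cite{GM82}. They combined iterated Mayer expansions with Brydges' analysis of Debye screening \cite{Bry78}. For other weights the all-temperature results known to us concern localisation. Bricmont, Fontaine and Lebowitz \cite{BFL82} showed that the solid-on-solid model has bounded variance for $d\ge3$, and van Engelenburg and Lis \cite{EL23} bounded the covariance for positive definite weights by a multiple of the Green function. Such bounds do not separate a massive field from a massless one. Recent work on localisation includes \cite{AGP26} for sloped surfaces and \cite{JL26} for the Ising interface. For the Wilson action at weak coupling, the results of Glimm and Jaffe \cite{GJ77} and Fr\"ohlich \cite{Fro79} give a logarithmically growing quark potential; see Chatterjee \cite{Cha26}. To our knowledge, linear growth was not known there.

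Our proof uses no expansion, and no maximum principle for the given field. It has two new ingredients. First, an arbitrary weight with positive Fourier transform is compared with a Gaussian weight with random resistances. Second, the multiscale analysis is replaced by one inequality between quadratic forms. Since $\Z^d$ is transient, many sites of a large block can be tied simultaneously to the block average, each with a strength independent of the size of the block. The field is an integer at each of these sites, and together they create a deep periodic potential for the average. Hence every model in our family can be compared with a model at \emph{low} temperature on the lattice of blocks, to which a Peierls argument applies.

Both comparisons rest on a duplicated-variable inequality for Gaussian sums (Lemma~\ref{L:gauss}). This is a version of inequalities of Ginibre \cite{Gin70}, Messager, Miracle-Sol\'e and Pfister \cite{MMP78}, Fr\"ohlich and Park \cite{FP78}, and Regev and Stephens-Davidowitz \cite{RS17}. The last of these was combined with mixtures of centred Gaussians in \cite{AHPS21,DEG26} to study delocalisation in two dimensions. The reduction of a gauge theory to its centre is due to Fr\"ohlich \cite{Fro79}.

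We do not prove exponential decay of correlations, and our constants are far from optimal. Weights whose Fourier transform changes sign, and gauge groups with finite centre such as $SU(N)$, are not covered.

Section~\ref{S:results} states the results. The comparison model is constructed in Section~\ref{S:construction}. In Section~\ref{S:estimates} we estimate it and prove Theorem~\ref{T:step} and its consequences. Theorem~\ref{T:var} is proved in Section~\ref{S:variance}.

\section{Notation and main results}\label{S:results}

Fix $d\ge3$ and $m\ge1$. The gradient of $h\colon\Z^d\to\Z^m$ is the $\Z^{m\times d}$-valued function
\[
(\nabla h)^s_j(x)=h^s(x+\ee_j)-h^s(x),\qquad s=1,\dots,m,\quad j=1,\dots,d .
\]
We identify $z=(x,j)$ with the edge from $x$ to $x+\ee_j$. A $\Z^{m\times d}$-valued function $b$ on sites is then an $m$-tuple of functions $b^s$ on edges. We write $\langle\cdot,\cdot\rangle$ for the standard scalar products.

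For $M\ge1$ let $\Pcal_M$ be the set of $p\colon\Z^{m\times d}\to\mathbb C$ with $p(0)=1$ and
\begin{equation}\label{E:class}
\sum_F(1+|F|^8)|p(F)|\le M,\qquad \hat p(\theta):=\sum_Fp(F)e^{-\ii\langle\theta,F\rangle}\ge\frac1M\quad\text{for all }\theta .
\end{equation}
In particular $\hat p$ is real. Complex values of $p$ are needed for gauge theories. Each of the following weights lies in $\Pcal_M$ for some $M$:
\begin{enumerate}
\item[(a)] $\exp(-\frac12\langle AF,F\rangle)$, for any symmetric positive definite $A$;
\item[(b)] $\exp(-\beta\sum_{s,j}|F^s_j|^q)$, for any $\beta>0$ and $0<q\le2$, the case $q=m=1$ being the solid-on-solid model;
\item[(c)] $\prod_{s,j}I_{F^s_j}(\beta)/I_0(\beta)$, where $I_n$ is the modified Bessel function.
\end{enumerate}
For (a) this follows from Poisson summation. The weights in (b) are mixtures of those in (a) by Bernstein's theorem, and in (c) the transform is a multiple of $\exp(\beta\sum\cos\theta^s_j)$. Small even perturbations of these weights, convex or not, also belong to the family.

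Let $p_x\in\Pcal_M$ for $x\in\Z^d$; translation invariance is not assumed. For a finite set $\Lambda\subset\Z^d$ and a finitely supported $a\colon\Z^d\to\Z^{m\times d}$ put
\begin{equation}
Z_\Lambda(a)=\sum_{h\colon h=0\text{ off }\Lambda}\ \prod_xp_x\bigl(\nabla h(x)+a(x)\bigr).
\end{equation}
We shall see that $Z_\Lambda(0)>0$. For a rectangle $S=\{0\}\times\prod_{j=2}^d\{1,\dots,R_j\}$ and $k\in\Z^m$, let $a_{S,k}$ equal $k\otimes\ee_1$ on $S$ and zero elsewhere. If $S$ is the cross-section of a box $\Lambda$ and the weights factorise over edges, then $Z_\Lambda(a_{S,k})$ is the partition function with boundary values $0$ on one side of $S$ and $k$ on the other.

\begin{theorem}\label{T:step}
There exist $\tau>0$ and $\ell\in\mathbb N$, depending only on $d$, $m$ and $M$, such that
\begin{equation}
|Z_\Lambda(a_{S,k})|\le e^{-\tau|S|}Z_\Lambda(0)
\end{equation}
for all finite $\Lambda$, all $k\ne0$ and all $S$ with $R_2,\dots,R_d\ge\ell$.
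\end{theorem}

If all $p_x$ are nonnegative, let $\mu_\Lambda$ be the probability measure on fields vanishing off $\Lambda$ with weight $\prod_xp_x(\nabla h(x))$.

\begin{theorem}\label{T:var}
Assume that $p_x\ge0$ for all $x$. There exists $C$, depending only on $d$, $m$ and $M$, such that for all finite $\Lambda$ and all $f\colon\Lambda\to\R^m$,
\begin{equation}
\int\langle f,h\rangle^2\,d\mu_\Lambda(h)\le C\sum_x|f(x)|^2 .
\end{equation}
\end{theorem}

Thus the sum of the field over a cube of side $L$ has variance $O(L^d)$, as for a massive field.

For convex potentials Theorem~\ref{T:step} gives a facet. Let $m=1$ and $p(F)=\prod_je^{-V(F_j)}$ with $V\colon\Z\to\R$ convex and even. Let $Z_L^\xi$ be the partition function in $\{1,\dots,L\}^d$ with boundary values $\xi$, the product being taken over the edges that meet the cube. The surface tension
\[
\sigma(u)=-\lim_{L\to\infty}L^{-d}\log Z_L^{\lfloor u\cdot x\rfloor}
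\]
is convex and has the symmetries of the cube \cite{She05}.

\begin{cor}\label{C:facet}
If $p\in\Pcal_M$, then for $0\le u\le1$ and $L\ge\ell$,
\[
Z_L^{\lfloor ux_1\rfloor}\le\exp\bigl(-\tau\lfloor uL\rfloor L^{d-1}\bigr)Z_L^0 .
\]
Consequently $\sigma(u)\ge\sigma(0)+\tau|u|_\infty$ for all $u\in\R^d$. This applies to $V(n)=\beta|n|^q$ for all $\beta>0$ and $1\le q\le2$.
\end{cor}

Finally, let $G$ be a compact Lie group and let $\zeta\colon\R/2\pi\Z\to G$ be a continuous homomorphism into its centre. Let $\Phi\colon G\to\R$ be smooth. The associated gauge theory on $\Z^3$ has link variables $g_l\in G$ and formal action $\sum_P\Phi(g_P)$. Here $g_P$, and likewise $g_\gamma$, is the ordered product around a plaquette $P$ or a loop $\gamma$.

\begin{theorem}\label{T:gauge}
There exist $\tau>0$ and $\ell$, depending only on $G$, $\zeta$ and $\Phi$, with the following property. Let $\pi$ be a finite-dimensional unitary representation of $G$ with $\pi(\zeta(t))=e^{\ii kt}\,\mathrm{id}$ for some $k\neq0$. Then, in every Gibbs measure and for every rectangular loop $\gamma$ with sides $R_2,R_3\ge\ell$,
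\[
|\langle\tr\pi(g_\gamma)\rangle|\le(\dim\pi)\,e^{-\tau R_2R_3}.
\]
In particular the area law holds for the defining representation of $U(N)$, $N\ge1$, with the Wilson action $\Phi(g)=-\beta\operatorname{Re}\tr g$, for every $\beta$.
\end{theorem}

\section{Construction of the comparison model}\label{S:construction}

Throughout this section $C$ depends only on $d$, $m$ and $M$ unless indicated otherwise. For $\ell\in\mathbb N$ and $y\in\Z^d$ we call $Q_y=\ell y+\{1,\dots,\ell\}^d$ a \emph{block}, and we identify it with $y$. Given a rectangular box $\Bcal\subset\Z^d$ of blocks, put $U=\bigcup_{y\in\Bcal}Q_y$. Let $X\supset U$ be finite, let $\Gamma$ be a subgroup of $(\Z^{m\times d})^X$, and set
\begin{equation}
Z(a)=\sum_{b\in\Gamma+a}\ \prod_{x\in X}p_x(b(x)).
\end{equation}
We treat two cases in parallel, in each of which we fix a component $s$.

\begin{enumerate}
\item[(F)] We are given $S$ with all $R_j\ge\ell$, and $k$ with $k^s\ne0$. We put $L_j=\lfloor R_j/\ell\rfloor$, $L=L_2$ and
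\[
\Bcal=\{-L,\dots,L-1\}^2\times\prod_{j=3}^d\{0,\dots,L_j-1\}.
\]
We assume that $X\supset S$ and $a=a_{S,k}$. The group $\Gamma$ is arbitrary, except that each $b\in\Gamma$ agrees, on the edges inside $U$, with the gradient of some $h\colon U\to\Z^m$.
\item[(D)] We are given $\Lambda$, and we put $\Gamma=\{\nabla h\colon h=0\text{ off }\Lambda\}$ and $a=0$. Blocks that do not meet $\Lambda$ are called \emph{exterior}. We take $X=U$, with $\Bcal$ so large that it contains the other blocks and their neighbours.
\end{enumerate}
In case (F) no block is exterior.

We begin with the correlation inequality.

\begin{lemma}\label{L:gauss}
Let $\Gamma'$ be a closed subgroup of a finite-dimensional Euclidean space, equipped with a Haar measure, and let $\Gamma\subset\Gamma'$ be a discrete subgroup. Put
\[
\Theta(a,\theta)=\sum_{v\in\Gamma+a}e^{-\frac12|v|^2+\ii\langle\theta,v\rangle},\qquad
\Theta'(a,\theta)=\int_{\Gamma'+a}e^{-\frac12|v|^2+\ii\langle\theta,v\rangle}\,dv .
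\]
Then, for all vectors $a,\theta,f$,
\begin{enumerate}
\item[(i)] $|\Theta(a,\theta)|\,\Theta'(0,0)\le\Theta(0,\theta)\,\Theta'(a,0)$,
\item[(ii)] $\bigl(\Theta(0,\theta+f)+\Theta(0,\theta-f)\bigr)\Theta'(0,0)\ge2\,\Theta(0,\theta)\,\Theta'(0,f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_\theta(t)=\sum_{v\in\Gamma+t}e^{-|v|^2+\ii\langle\theta,v\rangle}$. This function is $\Gamma$-periodic and $u_\theta(-t)=\overline{u_\theta(t)}$. In the product $\Theta(a,\theta)\Theta'(a',\theta')$, with variables $v$ and $v'$, substitute $t=\frac12(v+v')$. For fixed $v$, the point $t$ ranges over $H=\frac12(\Gamma'+a+a')$, to which we transport the Haar measure. We have
\begin{gather*}
|v|^2+|v'|^2=2|t|^2+2|v-t|^2,\\
\langle\theta,v\rangle+\langle\theta',v'\rangle=\langle\theta+\theta',t\rangle+\langle\theta-\theta',v-t\rangle .
\end{gather*}
Summing over $v$, and then over the $\Gamma$-translates of $t$, we obtain
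\begin{equation}\label{E:dup}
\Theta(a,\theta)\Theta'(a',\theta')=\int_{H/\Gamma}u_{\theta+\theta'}(t)\,u_{\theta-\theta'}(a-t)\,dt .
\end{equation}

(i): Take $H=\frac12(\Gamma'+a)$. By \eqref{E:dup} the left-hand side is $|\int u_\theta(t)u_\theta(a-t)\,dt|$ and the right-hand side is $\int|u_\theta|^2$. The map $t\mapsto a-t$ preserves $H/\Gamma$ and its measure, so the Cauchy--Schwarz inequality applies.

(ii): Take $H=\frac12\Gamma'$. The left-hand side is $\int|u_{\theta+f}|^2+\int|u_{\theta-f}|^2$. The right-hand side is real and equals $2\int u_{\theta+f}\overline{u_{\theta-f}}$.
\end{proof}

The next lemma extracts Gaussian factors from a general weight.

\begin{lemma}\label{L:weights}
There are numbers $v_i>0$, $i\ge0$, depending only on $M$, such that every $p\in\Pcal_M$ is an $\ell^1$-convergent sum
\[
p=\sum_{i\ge0}p^{(i)},\qquad p^{(i)}(F)=e^{-|F|^2/2v_i}q^{(i)}(F),
\]
where $q^{(i)}$ has finite support, $\hat q^{(i)}\ge0$, $\hat p^{(i)}\ge0$ and $\sum_iv_i^4\hat p^{(i)}\le C\hat p$.
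\end{lemma}

\begin{proof}
Let $N$ be an integer with $3M2^{-8N}\le1/(2M)$, and choose $v_0$ so large that $M(e^{4^N/2v_0}-1)\le1/(2M)$. For $i\ge1$ put
\[
v_i=4^{N+i},\qquad D_i=\{2^{N+i-1}<|F|\le2^{N+i}\},\qquad\epsilon_i=2\sum_{F\in D_i}|p(F)|,
\]
and define
\[
q^{(i)}=p\,e^{|F|^2/2v_i}1_{D_i}+\epsilon_i\delta_0,\qquad
q^{(0)}=p\,e^{|F|^2/2v_0}1_{\{|F|\le2^N\}}-\sum_{i\ge1}\epsilon_i\,\delta_0 .
\]
Then $\sum_ip^{(i)}=p$. Since $p(-F)=\overline{p(F)}$, all $\hat q^{(i)}$ are real. For $i\ge1$ we have $0\le\hat q^{(i)}\le2\epsilon_i$. The choice of $N$ and $v_0$ gives $\|q^{(0)}-p\|_1\le1/M$, so $\hat q^{(0)}\ge0$ as well.

Now $\hat p^{(i)}$ is the convolution of $\hat q^{(i)}$ with a probability density on the torus. Hence $0\le\hat p^{(i)}\le2\epsilon_i$ for $i\ge1$, and $0\le\hat p^{(0)}\le\hat p$. Finally $v_i^4\le2^8|F|^8$ on $D_i$, so that $\sum_{i\ge1}v_i^4\epsilon_i\le2^9M\le2^9M^2\hat p$.
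\end{proof}

Apply the lemma to every $p_x$. This gives $Z(a)=\sum_\bi Z_\bi(a)$, where $\bi=(i_x)_{x\in X}$ and $Z_\bi$ is defined with the weights $p_x^{(i_x)}$. Let $\Gamma^\perp$ be the annihilator of $\Gamma$ in the dual torus, with its normalised Haar measure. Since $\int_{\Gamma^\perp}e^{-\ii\langle\omega,b\rangle}d\omega=1_\Gamma(b)$, we have
\[
Z_\bi(0)=\int_{\Gamma^\perp}\prod_x\hat p_x^{(i_x)}(\omega_x)\,d\omega,\qquad Z(0)=\int_{\Gamma^\perp}\prod_x\hat p_x(\omega_x)\,d\omega>0 .
\]
Let $\PP$ be the law of the pair $(\bi,\omega)$ with density $Z(0)^{-1}\prod_x\hat p_x^{(i_x)}(\omega_x)$, and let $\E$ be the corresponding expectation. Then $\PP(\bi)=Z_\bi(0)/Z(0)$. We call $r_x=v_{i_x}$ the \emph{resistance} at $x$, and we put $r_z=r_x$ for $z=(x,j)$. By Lemma~\ref{L:weights},
\begin{equation}\label{E:indep}
\text{given $\omega$, the $r_x$ are independent and }\E[r_x^4\mid\omega]\le C .
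\end{equation}

Next we introduce the flows that tie sites to block averages. Write $\bar h_y$ for the average of a scalar function $h$ over $Q_y$. For $x,x'\in Q_y$ choose a monotone lattice path from $x'$ to $x$ that stays within distance $d$ of the straight segment. Let $w_x$ be the average over $x'\in Q_y$ of the signed edge indicators of these paths. Then $w_x$ is supported on edges inside $Q_y$, and
\begin{equation}\label{E:wx}
\langle w_x,\nabla h\rangle=h(x)-\bar h_y,\qquad|w_x(z)|\le C(1+\dist(z,x))^{1-d}.
\end{equation}
For the bound, note that the points $x'$ whose path uses an edge at distance $t\ge1$ from $x$ lie in a cone of height $C\ell$ and aperture $C/t$. There are at most $C\ell^dt^{1-d}$ of them.

A \emph{bond} is a pair $e=(y,j)$ with $j\in\{1,2\}$ and $y,y+\ee_j\in\Bcal$. The bonds divide $\Bcal$ into two-dimensional \emph{slices}. Let $w_e$ be the average over $x\in Q_y$ of the indicators of the straight paths from $x$ to $x+\ell\ee_j$. It is supported on edges inside $Q_y\cup Q_{y+\ee_j}$, and
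\begin{equation}\label{E:we}
\langle w_e,\nabla h\rangle=\bar h_{y+\ee_j}-\bar h_y,\qquad|w_e|\le\ell^{1-d}.
\end{equation}

Let $n\in\mathbb N$ and $\ell\ge2n^2$. In each block choose $2n$ sites, called \emph{pins}, at mutual distances at least $\ell/4n$. Let $\alpha$ run over all pins and all bonds, and put
\[
W_*(z)=\sum_\alpha|w_\alpha(z)|,\qquad\rho_\alpha=2\sum_zr_z|w_\alpha(z)|W_*(z).
\]

\begin{lemma}\label{L:flows}
For every real function $b$ on edges,
\begin{equation}\label{E:forms}
\sum_\alpha\frac{\langle w_\alpha,b\rangle^2}{\rho_\alpha}\le\frac12\sum_z\frac{b(z)^2}{r_z}.
\end{equation}
Moreover, there is $C_1=C_1(d,m,M)$ such that for all pins $x$ and bonds $e$,
\begin{equation}\label{E:rho}
\E[\rho_x\mid\omega]\le C_1,\qquad\E[\rho_e^4\mid\omega]^{1/4}\le C_1n/\ell .
\end{equation}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\[
\langle w_\alpha,b\rangle^2\le\frac{\rho_\alpha}2\sum_{z\colon W_*(z)>0}\frac{|w_\alpha(z)|}{W_*(z)}\,\frac{b(z)^2}{r_z}.
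\]
Dividing by $\rho_\alpha$ and summing over $\alpha$ gives \eqref{E:forms}.

Now we use $d\ge3$. From \eqref{E:wx} and \eqref{E:we} we get, for pins $x\ne x'$ and bonds $e,e'$,
\begin{gather*}
\sum_zw_x^2\le C,\qquad\sum_z|w_xw_{x'}|\le C|x-x'|^{2-d}\le Cn/\ell,\\
\sum_z|w_xw_e|+\sum_z|w_ew_{e'}|\le C\ell^{2-d}\le C/\ell .
\end{gather*}
Each flow overlaps with at most $4n$ flows of pins and a bounded number of flows of bonds. Hence $\sum_z|w_x|W_*\le C(1+n^2/\ell)\le C$ and $\sum_z|w_e|W_*\le Cn/\ell$. Together with \eqref{E:indep} and Minkowski's inequality this proves \eqref{E:rho}.
\end{proof}

We can now define the comparison model. It depends on $\bi$ and on two further parameters $J,\kappa>0$. A non-exterior block is \emph{good} if at least $n$ of its pins satisfy $\rho_x\le1/\kappa$ and all bonds at the block satisfy $\rho_e\le1/J$. Otherwise it is \emph{bad}. Let $\Gcal$ be the set of good blocks. In each good block select $n$ pins with $\rho_x\le1/\kappa$ and call them \emph{active}. Put $J_e=\min(J,1/\rho_e)$ and
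\begin{equation}\label{E:W}
\vartheta(t)=\sum_{N\in\Z}e^{-\frac\kappa2(t-N)^2},\qquad W=\frac{\vartheta^n}{\int_0^1\vartheta^n}.
\end{equation}
The function $W$ is positive, even and $1$-periodic. It has mean one and nonnegative Fourier coefficients. For $\varphi\colon\Bcal\to\R$ and a bond $e=(y,j)$ write $\nabla\varphi(e)=\varphi_{y+\ee_j}-\varphi_y$. For a real function $c$ on bonds and $\Acal\subset\Gcal$ define
\begin{equation}\label{E:Y}
Y_\Acal(c)=\int\exp\Bigl(-\frac12\sum_eJ_e\bigl(\nabla\varphi(e)+c(e)\bigr)^2\Bigr)\prod_{y\in\Acal}W(\varphi_y)\,d\varphi,\qquad Y=Y_\Gcal .
\end{equation}
In case (F) we integrate over all $\varphi$, except that in each slice one fixed block has its value restricted to $[0,1)$. In case (D) we set $\varphi=0$ on the exterior blocks and integrate over the remaining values. In that case $\langle\cdot\rangle_\bi$ denotes expectation with respect to the normalised integrand of $Y(0)$.

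Put $\bar a(e)=\langle w_e,a^s\rangle$. In case (F), $\bar a$ equals $k^s$ on the bonds $(y,1)$ with $y_1=-1$ and $y_2\ge0$, and vanishes on all other bonds. Also $\langle w_x,a^s\rangle=0$ for all $x$, because $a$ lives on edges between different blocks.

\begin{prop}\label{P:compare}
\begin{enumerate}
\item[(i)] In case (F), $\ |Z(a)|\le Z(0)\,\E\bigl[Y(\bar a)/Y(0)\bigr]$.
\item[(ii)] In case (D), let all $p_x$ be nonnegative. For $f\colon\Lambda\to\R$ put $\bar f_y=\sum_{x\in Q_y}f(x)$. Then
\[
\int\langle f,h^s\rangle^2d\mu_\Lambda\le\E\Bigl\langle\Bigl(\sum_y\bar f_y\varphi_y\Bigr)^2\Bigr\rangle_\bi+C\ell^{2d}\sum_xf(x)^2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\bi$. Equip $E=(\R^{m\times d})^X$ with the form $\Ecal(b)=\sum_x|b(x)|^2/r_x$. Let $E_1$ be the space of real vectors $t$ indexed by the bonds and the active pins, with the form $\Ecal_1(t)=\sum_eJ_et_e^2+\kappa\sum_xt_x^2$. Define $T\colon E\to E_1$ by $(Tb)_\alpha=\langle w_\alpha,b^s\rangle$. By \eqref{E:forms} we have $\Ecal_1(Tb)\le\frac12\Ecal(b)$. Therefore
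\[
|(t,b)|^2=\Ecal_1(t)+\bigl(\Ecal(b)-\Ecal_1(Tb)\bigr)
\]
is a Euclidean norm on $E_1\times E$, and $\iota b=(Tb,b)$ is an isometric embedding of $E$.

Let $\Gamma_1\subset E_1$ consist of the vectors of the form
\[
t_e=\nabla\varphi(e),\qquad t_x=N_x-\varphi_y\quad\text{for active }x\in Q_y,
\]
where the $N_x$ are integers and $\varphi$ is real and vanishes on exterior blocks. This is the sum of a rational subspace and a group of integer vectors, so it is a closed subgroup. By \eqref{E:wx} and \eqref{E:we} it contains $T\Gamma$: take $\varphi=\bar h^s$ and $N_x=h^s(x)$. We may thus apply Lemma~\ref{L:gauss} to $\iota\Gamma\subset\Gamma'=\Gamma_1\times E$.

The Gaussian weight on $\Gamma'$ factorises. On $\Gamma_1$, a Haar measure is given by $d\varphi$ as in \eqref{E:Y} times counting measure in the $N_x$. Summing over $N_x$ produces one factor $\vartheta(\varphi_y)$ for each active pin. Hence
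\begin{equation}\label{E:ratio}
\Theta'(\iota a,0)/\Theta'(0,0)=Y(\bar a)/Y(0).
\end{equation}
By Lemma~\ref{L:weights}, $\prod_xq_x^{(i_x)}(b(x))$ is the integral of characters of $b$ against a finite positive measure. Each such character extends to $E_1\times E$. So there is a finite positive measure $\nu$, independent of $a$, with $Z_\bi(a)=\int\Theta(\iota a,\theta)\,d\nu(\theta)$.

(i): Lemma~\ref{L:gauss}(i) and \eqref{E:ratio} give $|Z_\bi(a)|\le Z_\bi(0)Y(\bar a)/Y(0)$. Now sum over $\bi$.

(ii): Put $g=\sum_xf(x)w_x$, so that $\langle f,h^s\rangle=\sum_y\bar f_y\bar h^s_y+\langle g,\nabla h^s\rangle$. On $\Gamma_1$, the value $\varphi_y$ is a linear function of $t$, obtained by summing along a path to an exterior block. Hence there is a linear functional $\lambda$ on $E_1\times E$ with
\[
\lambda=\sum_y\bar f_y\varphi_y+\langle g,b^s\rangle\ \text{ on }\Gamma',\qquad\lambda(\iota\nabla h)=\langle f,h^s\rangle .
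\]
Let $\langle\cdot\rangle'_\bi$ denote expectation for the normalised Gaussian weight on $\Gamma'$. Apply Lemma~\ref{L:gauss}(ii) to the functional $\epsilon\lambda$, integrate against $\nu$ and sum over $\bi$. This gives
\[
\int\cos\bigl(\epsilon\langle f,h^s\rangle\bigr)d\mu_\Lambda\ge\E\langle\cos\epsilon\lambda\rangle'_\bi\ge1-\frac{\epsilon^2}2\E\langle\lambda^2\rangle'_\bi .
\]
By Fatou's lemma, $\int\langle f,h^s\rangle^2d\mu_\Lambda\le\E\langle\lambda^2\rangle'_\bi$. Under $\langle\cdot\rangle'_\bi$ the field $\varphi$ has the law $\langle\cdot\rangle_\bi$, and $b$ is an independent centred Gaussian vector whose form is at least $\frac12\Ecal$. So $\langle g,b^s\rangle$ contributes at most $2\,\E\sum_zr_zg(z)^2\le C\ell^{2d}\sum_xf(x)^2$.
\end{proof}

\section{Estimates for the comparison model and proof of Theorem~\ref{T:step}}\label{S:estimates}

The Peierls argument needs no lower bound on partition functions beyond the following observation.

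\begin{lemma}\label{L:positive}
For all $\Acal\subset\Gcal$ and all real $c$ we have $Y_\Acal(c)\le Y_\Acal(0)\le Y(0)$.
\end{lemma}

\begin{proof}
Expand the factors $W$ in Fourier series. Then $Y_\Acal(c)=\sum_q\prod_y\hat W(q_y)\,I_q(c)$, where $q$ runs over the integer functions supported in $\Acal$ and
\[
I_q(c)=\int e^{2\pi\ii\langle q,\varphi\rangle}\exp\Bigl(-\frac12\sum_eJ_e(\nabla\varphi+c)^2\Bigr)d\varphi .
\]
In case (F) this integral vanishes unless $q$ sums to zero in each slice, and if it does we may fix one value of $\varphi$ per slice to be zero. So in both cases a nonzero $I_q(c)$ is a nondegenerate Gaussian integral. Completing the square shows that $|I_q(c)|\le I_q(0)$. Since $\hat W\ge0$, the first inequality follows. Since $\hat W(0)=1$, the series for $Y_\Acal(0)$ is part of the nonnegative series for $Y(0)$. This proves the second.
\end{proof}

Let $u_e$ be independent uniform variables in $[0,1]$, indexed by the bonds. They will be needed only in Section~\ref{S:variance}. Define a finite measure $\MM$ on quadruples $(\bi,\omega,\varphi,u)$ as follows. The pair $(\bi,\omega)$ has law $\PP$. Given this pair, $\varphi$ is weighted by the integrand of $Y(\bar a)$ divided by $Y(0)$, and $u$ is independent. The total mass of $\MM$ is $\E[Y(\bar a)/Y(0)]$. In case (D), $\MM$ is a probability measure.

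Write $\eta=\nabla\varphi+\bar a$ and let $0<\delta\le\frac18$. A non-exterior block $y$ is called \emph{defective} if at least one of the following holds:
\begin{enumerate}
\item[(1)] $y$ is bad;
\item[(2)] $y$ is good and $\dist(\varphi_y,\Z)>\delta$;
\item[(3)] $y$ is good and $|\eta(e)|\ge\frac34$ for some bond $e$ at $y$;
\item[(4)] $u_e\le2J\delta$ for some bond $e$ at $y$.
\end{enumerate}

\begin{lemma}\label{L:defects}
Let $\varepsilon=(8e)^{-4}$. The parameters $J,\delta,\kappa,n,\ell$ can be chosen, depending only on $d$, $m$ and $M$, so that for every set $D$ of non-exterior blocks
\[
\MM(\text{all blocks in $D$ are defective})\le\varepsilon^{|D|}.
\]
\end{lemma}

\begin{proof}
Put $\varepsilon'=\varepsilon/14$. Choose successively $J$, $\delta$ and $\kappa$ with
\[
e^{-J/8}\le\varepsilon',\qquad(2J\delta)^{1/2}\le\varepsilon',\qquad2C_1\kappa\le\tfrac12\varepsilon'^{\,9}.
\]
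All Fourier coefficients of $\vartheta$ are positive, so $\vartheta$ attains its maximum exactly on $\Z$. We can therefore choose $n$ so large that $W(t)\le\varepsilon'$ whenever $\dist(t,\Z)>\delta$. Finally choose $\ell\ge2n^2$ with $4C_1Jn/\ell\le\frac12\varepsilon'^{\,9}$.

By \eqref{E:rho} and Markov's inequality,
\[
\PP(y\text{ is bad}\mid\omega)\le2C_1\kappa+4C_1Jn/\ell\le\varepsilon'^{\,9}.
\]
This event depends only on the resistances in $Q_y$ and in its four neighbours in the slice. Any set $D_1$ of blocks contains at least $|D_1|/9$ blocks whose first two coordinates are congruent modulo $3$. Thus \eqref{E:indep} gives
\begin{equation}\label{E:bad}
\PP(\text{all blocks in $D_1$ are bad})\le\varepsilon'^{\,|D_1|}.
\end{equation}

Assign to each $y\in D$ one reason for being defective, specifying the bond in (3) and (4) and the sign of $\eta(e)$ in (3). There are at most $14^{|D|}$ assignments. Fix one, and let $D_1,\dots,D_4$ be the corresponding partition of $D$. Fix also $\bi$ such that $D_2\cup D_3\subset\Gcal$.

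At least $|D_3|/2$ distinct bonds are specified in (3), and $J_e=J$ on all of them. If $\pm\eta\ge\frac34$, then
\[
e^{-\frac J2\eta^2}\le e^{-J/4}e^{-\frac J2(\eta\mp1)^2}.
\]
We use this bound on the specified bonds, and we use $W\le\varepsilon'$ on $D_2$. The integral over those $\varphi$ that realise the assignment is then at most
\[
\varepsilon'^{\,|D_2|}e^{-J|D_3|/8}\,Y_{\Gcal\setminus D_2}(c)\le\varepsilon'^{\,|D_2|+|D_3|}\,Y(0),
\]
for a suitable $c$, by Lemma~\ref{L:positive}. The conditions on $u$ have probability at most $(2J\delta)^{|D_4|/2}\le\varepsilon'^{\,|D_4|}$. Together with \eqref{E:bad}, this shows that each assignment has mass at most $\varepsilon'^{\,|D|}$.
\end{proof}

The parameters are fixed from now on. We write $[\varphi_y]$ for an integer nearest to $\varphi_y$.

\begin{prop}\label{P:area}
In case (F) we have $|Z(a)|\le e^{-\tau|S|}Z(0)$ with $\tau=(2\ell)^{1-d}$.
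\end{prop}

\begin{proof}
Fix $\varphi$ and a slice. The slice is a square of $2L\times2L$ blocks. The integer-valued function $\nabla[\varphi]+\bar a$ on its bonds has circulation $\pm k^s\ne0$ around the central face and circulation zero around all other bounded faces.

Consider the faces that can be reached from the central face by crossing only bonds on which this function is nonzero. They include the unbounded face. Indeed, otherwise the sum of their circulations would equal both $\pm k^s$ and zero. So there is a self-avoiding dual path of $L$ steps from the central face that crosses only such bonds.

Each of these bonds has a defective endpoint. For if both endpoints are good and have values within $\delta$ of $\Z$, then $|\eta(e)|\ge1-2\delta\ge\frac34$. There are at most $4^L$ paths and $2^L$ ways to choose one endpoint of each bond, and every choice yields at least $L/4$ distinct blocks.

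This holds in each of the $K=L_3\cdots L_d$ slices. By Lemma~\ref{L:defects}, the total mass of $\MM$ therefore satisfies
\[
\E\bigl[Y(\bar a)/Y(0)\bigr]\le\bigl(8^L\varepsilon^{L/4}\bigr)^K=e^{-LK}.
\]
Since $LK=\prod_{j\ge2}\lfloor R_j/\ell\rfloor\ge(2\ell)^{1-d}|S|$, the claim follows from Proposition~\ref{P:compare}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:step}]
Apply Proposition~\ref{P:area} with $\Gamma=\{\nabla h\colon h=0\text{ off }\Lambda\}$ and a sufficiently large set $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:facet}]
Since $V$ is convex, the weight $w$ of a configuration satisfies $w(h)w(h')\le w(h\vee h')w(h\wedge h')$. The four functions theorem \cite{AD78} states that such an inequality survives summation, and so
\[
Z_L^\xi Z_L^{\xi'}\le Z_L^{\xi\vee\xi'}Z_L^{\xi\wedge\xi'}.
\]
On $\{0,\dots,L+1\}^d$ we have $\lfloor ux_1\rfloor=\sum_{i=1}^N\chi_i$, where $\chi_i=1_{\{x_1>t_i\}}$ with $0\le t_1<\dots<t_N\le L$ and $N\ge\lfloor uL\rfloor$. Put $\xi_i=\chi_1+\dots+\chi_i$ and apply the inequality to $\xi_i$ and the constant $i-1$. Their maximum is $i-1+\chi_i$ and their minimum is $\xi_{i-1}$. Hence
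\[
Z_L^{\xi_i}Z_L^0\le Z_L^{\chi_i}Z_L^{\xi_{i-1}}.
\]
Subtracting $\chi_i$ from the field and using Theorem~\ref{T:step} gives $Z_L^{\chi_i}\le e^{-\tau L^{d-1}}Z_L^0$. The first claim follows by induction on $i$.

It implies $\sigma(u\ee_1)\ge\sigma(0)+\tau u$ for $0\le u\le1$, and by convexity for all $u\ge0$. Convexity and symmetry also give $\sigma(u)\ge\sigma(|u_j|\ee_1)$ for $u\in\R^d$ and every $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gauge}]
Let $\Lcal$ be the set of links in a large cube around $\gamma$. It suffices to bound the expectation conditioned on the variables outside $\Lcal$. The substitution $g_l\mapsto\zeta(t_l)g_l$, $l\in\Lcal$, preserves Haar measure. Since $\zeta$ is central, it replaces $g_P$ by $\zeta(t_P)g_P$ and multiplies $\tr\pi(g_\gamma)$ by $e^{\ii kt_\gamma}$, where $t_P$ and $t_\gamma$ are the oriented sums around $P$ and $\gamma$. Average over independent uniform $t_l$. The conditional expectation is then bounded in modulus by $(\dim\pi)\sup_g|I_g(k)|/I_g(0)$, where
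\[
I_g(k)=\int e^{\ii kt_\gamma}\prod_Pw_P(t_P)\prod_{l\in\Lcal}\frac{dt_l}{2\pi},\qquad w_P(t)=e^{-\Phi(\zeta(t)g_P)},
\]
and $P$ runs over the plaquettes containing a link of $\Lcal$.

Write $w_P(t)=c_P\sum_{n\in\Z}p_P(n)e^{-\ii nt}$ with $p_P(0)=1$. The functions $w_P$ are bounded below, and bounded in $C^{10}$, uniformly in $g$ and $P$. Thus the $p_P$ satisfy the one-variable form of \eqref{E:class} with a uniform constant. Integrating over $t$ gives
\[
I_g(k)=\prod_Pc_P\sum_{b\colon\partial b=k\gamma\text{ on }\Lcal}\ \prod_Pp_P(b_P),
\]
where $b$ runs over the integer $2$-chains on these plaquettes.

Identify the plaquettes with the edges of the dual lattice. The sum then runs over $\Gamma+a_{S,k}$, where $S$ corresponds to the rectangle spanning $\gamma$ and $\Gamma=\{b\colon\partial b=0\text{ on }\Lcal\}$. The condition $\partial b=0$ on a link says that $b$ has zero circulation around the dual plaquette. If the cube is large enough, every $b\in\Gamma$ is therefore a gradient on the box $U$.

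For a dual site $x$, let $p_x$ be the product of the weights of the three edges $(x,j)$, with weight $\delta_0$ for edges that do not occur. Then $p_x\in\Pcal_M$ with $M$ independent of $g$, $\gamma$ and $\Lcal$. Proposition~\ref{P:area}, with $d=3$ and $m=1$, gives $|I_g(k)|\le e^{-\tau R_2R_3}I_g(0)$.
\end{proof}

\section{Decay in the comparison model and proof of Theorem~\ref{T:var}}\label{S:variance}

We now work in case (D), and we write $\MM[\,\cdot\,]=\E\langle\cdot\rangle_\bi$ for expectation. Constants may depend on the parameters fixed in Lemma~\ref{L:defects}, hence only on $d$, $m$ and $M$.

\begin{prop}\label{P:decay}
If $y$ and $y'$ lie in different slices, then $\MM[\varphi_y\varphi_{y'}]=0$. If they lie in the same slice, then
\[
0\le\MM[\varphi_y\varphi_{y'}]\le Ce^{-|y-y'|_\infty/2}.
\]
\end{prop}

\begin{proof}
Given $\bi$, the slices are independent and $\varphi$ is symmetric. This gives the first claim, once the moment bound \eqref{E:moment} below is known. Fix a slice and extend it to a copy of $\Z^2$ by exterior blocks, on which $\varphi=0$. Exterior blocks are regarded as non-defective.

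\emph{Step 1: the set of non-defective blocks.}
Let $\Ccal$ be the unique infinite connected component of non-defective blocks. For two adjacent non-defective blocks we have $|\nabla[\varphi]|<\frac34+2\delta\le1$, so $[\varphi]$ takes the same value on both. Hence $|\varphi|\le\delta$ on $\Ccal$.

Let $K_y$ be the component of $y$ in the complement of $\Ccal$, with $K_y=\varnothing$ if $y\in\Ccal$. We measure diameters in $|\cdot|_\infty$ and set $\diam\varnothing=-\infty$. The set $K_y$ is finite and connected, and its complement is connected. By a standard fact on lattice boundaries \cite{Tim13}, the blocks of $K_y$ adjacent to its complement then form a $*$-connected set, that is, a set which is connected when diagonal steps are allowed. These blocks are adjacent to $\Ccal$, so they are defective.

Consequently, if $\diam K_y=t$, there is a self-avoiding $*$-path of $t+1$ defective blocks starting within distance $t$ of $y$. Lemma~\ref{L:defects} yields
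\begin{equation}\label{E:hole}
\MM(\diam K_y\ge t)\le\sum_{t'\ge t}(2t'+1)^28^{t'}\varepsilon^{t'+1}\le Ce^{-t}.
\end{equation}

\emph{Step 2: moments.}
Completing the square and using Lemma~\ref{L:positive}, we find for each bond $e$ and $\lambda\in\R$
\[
\bigl\langle e^{\lambda\nabla\varphi(e)}\bigr\rangle_\bi=e^{\lambda^2/2J_e}\,\frac{Y(-\lambda J_e^{-1}1_e)}{Y(0)}\le e^{\lambda^2/2J_e}.
\]
Hence $\MM[\nabla\varphi(e)^8]\le C\,\E J_e^{-4}\le C$ by \eqref{E:rho}. Follow the bonds $e_t=(y+t\ee_1,1)$, $t\ge0$, until they first reach $\Ccal$. This shows that
\[
|\varphi_y|\le\delta+\sum_{t\ge0}|\nabla\varphi(e_t)|\,1_{\{\diam K_y\ge t\}}.
\]
H\"older's inequality and \eqref{E:hole} now give
\begin{equation}\label{E:moment}
\MM[\varphi_y^4]\le C .
\end{equation}

\emph{Step 3: signs.}
Since $W$ is even, given $\bi$ and $|\varphi|$ the signs of $\varphi$ form an Ising model without field, with couplings $J_e|\varphi_y\varphi_{y'}|$. Call a bond $e$ with endpoints $y,y'$ \emph{open} if
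\[
\varphi_y\varphi_{y'}>0\quad\text{and}\quad u_e\le1-e^{-2J_e\varphi_y\varphi_{y'}}.
\]
In this Edwards--Sokal coupling \cite{ES88}, the open clusters carry conditionally independent uniform signs. Therefore, for arbitrary $y\ne y'$,
\begin{equation}\label{E:ES}
\MM[\varphi_y\varphi_{y'}]=\MM\bigl[|\varphi_y\varphi_{y'}|\,1_{\{y\text{ is joined to }y'\text{ by open bonds}\}}\bigr].
\end{equation}

No open bond has an endpoint in $\Ccal$. This is clear if the endpoint is exterior. Otherwise the product of the two values is at most $\delta(\delta+\frac34)\le\delta$ in modulus. An open bond would then have $u_e\le2J\delta$, and the endpoint would be defective.

The event in \eqref{E:ES} thus implies $y'\in K_y$, and so $\diam K_y\ge|y-y'|_\infty$. The proposition follows from \eqref{E:hole}, \eqref{E:moment} and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:var}]
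It suffices to treat each component $s$ separately, with a scalar function $f$. By Proposition~\ref{P:decay}, the nonnegative symmetric matrix $\MM[\varphi_y\varphi_{y'}]$ has row sums bounded by $C$. Hence
\[
\MM\Bigl[\Bigl(\sum_y\bar f_y\varphi_y\Bigr)^2\Bigr]\le C\sum_y\bar f_y^{\,2}\le C\ell^d\sum_xf(x)^2 .
\]
Since $\ell$ depends only on $d$, $m$ and $M$, Proposition~\ref{P:compare}(ii) completes the proof.
\end{proof}

\end{document}
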